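\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyps}[thm]{Hypotheses}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Cox{\hfill$\Box$}
\def\Pf{\noindent{\sc Proof:} }
\def\jap#1{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\begin{center}
{\large\bf Sharp $L^p$ estimates for hyperbolic equations with constant
coefficients\\ and multiple characteristics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf ABSTRACT:} At a fixed time, solutions of a strictly hyperbolic
system in $d$ space variables lose at most $(d-1)|1/p-1/2|$ derivatives in
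$L^p$. When the characteristic roots cross, the general bound has had $d$ in
place of $d-1$. We prove the bound with $d-1$, endpoint included, for every
constant coefficient first order system that is well posed in $L^2$. More
generally, every $L^2$ estimate for a hyperbolic equation with constant
coefficients yields an $L^p$ estimate with this additional loss. Multiplicities
and lower order terms are unrestricted. We determine which homogeneous first
order systems attain the bound, and we give an example in which the multiple
characteristics cause a greater loss than the simple ones. The proof writes the
fundamental solution as an integral over a projective cycle and deduces that it
changes monotonicity a bounded number of times on every line.

\tableofcontents

\begin{center}
{\bf Glossary of notation}\\[1ex]
\begin{tabular}{ll}
$\gamma_p$ & the number $|1/p-1/2|$\\
$\jap{\xi}$ & $(1+|\xi|^2)^{1/2}$\\
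$M_p$ & the Fourier multipliers of $L^p(\R^d)$\\
$G_j$ & the part of $G$ with frequencies near $2^j$\\
$P,\ P_n$ & a hyperbolic polynomial and its leading homogeneous part\\
$m_t,\ G^t$ & a propagator and its convolution kernel\\
$S^\rho$ & the open $\rho$-neighborhood of the set $S$\\
$r$ & the largest rank of the Hessian of a characteristic root\\
$\sigma(p)$ & the optimal loss of derivatives in $L^p$
\end{tabular}
\end{center}

\section{Introduction}

\subsection{Background and motivation}

Consider a first order system with constant $N\times N$ coefficients,
\begin{equation}\label{eq:system}
\partial_t u=\sum_{j=1}^d A_j\,\partial_{x_j}u+Bu ,\qquad x\in\R^d,\quad d\ge2 ,
\end{equation}
and suppose that its Cauchy problem is well posed in $L^2$. This holds, for
example, when the $A_j$ are Hermitian. For $p\ne2$ such a system is rarely well
posed in $L^p$. Brenner~\cite{Br1} showed that in the Hermitian case the $A_j$
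would have to commute; see~\cite{DH} for related obstructions for systems of
mixed order. One therefore asks how many derivatives of $u(0)$ must lie in
$L^p$ in order that $u(t)$ lie in $L^p$. Write $\gamma_p:=|1/p-1/2|$.

For the wave equation and $1<p<\infty$ the answer is $(d-1)\gamma_p$, by work
of Miyachi~\cite{Mi} and Peral~\cite{Pe}. Seeger, Sogge and Stein~\cite{SSS}
proved the same bound for Fourier integral operators, hence for all strictly
hyperbolic systems. Their argument requires the characteristic roots, that is,
the eigenvalues of $A(\xi):=\sum\xi_jA_j$, to be smooth for $\xi\neq0$. From
dimension three on this often fails. The roots of Maxwell's equations in a
biaxial crystal meet at conical points, and larger systems can have far more
complicated singularities.

For arbitrary multiplicities, Brenner~\cite{Br2} proved that any loss exceeding
$d\gamma_p$ suffices, and he gave lower bounds in terms of the Hessians of the
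roots. These lower bounds never exceed $(d-1)\gamma_p$. As far as we know, the
gap between $d$ and $d-1$ has since been closed only under assumptions on how
the roots meet. The purpose of this paper is to close it in general.

Our main result, Theorem~\ref{th:main}, applies to all operators that are
hyperbolic in the sense of G{\aa}rding. For the system~\eqref{eq:system} it
says that
\begin{equation}\label{eq:preview}
\|u(t)\|_{L^p}\le C\,\|(1-\Delta)^{(d-1)\gamma_p/2}u(0)\|_{L^p},
\qquad 1<p<\infty,\quad 0\le t\le T .
\end{equation}
Theorem~\ref{th:sharp} shows that, when $B=0$, the exponent is optimal exactly
when some root has a Hessian of rank $d-1$ somewhere.

One might expect~\eqref{eq:preview} to hold because the multiple
characteristics are too sparse to matter. The following example shows that they
do matter. Let $\R^d$ be the space of real symmetric $N\times N$ matrices and
let $A(\xi)=\xi$. The simple roots have Hessians of rank $N-1$, which suggests
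a loss of $(N-1)/2$ derivatives in $L^1$. We show in Section~\ref{ss:sym} that
the loss is at least $N-2$.

\subsection{Methods and organization}

Our integral representation parallels one in the work of Baryshnikov and Pemantle~\cite{BP} on Taylor
coefficients of rational functions with quadratic singularities, which in turn
builds on Atiyah, Bott and G{\aa}rding~\cite{ABG}. Its derivation has three steps.
Hyperbolicity is used to keep the chain of integration away from a singular
pole variety, so that the singularities never have to be resolved. The
integrand is then expanded in inverse powers of the leading homogeneous part of
its denominator \cite[\S2.7]{BP}. Lastly the radial variable is integrated out,
which leaves an integral over a cycle in projective space \cite[\S6.6]{BP}.

In~\cite{BP} that integral is evaluated for a quadratic cone and a plane. For a
general hyperbolic polynomial it cannot be evaluated, and we do not try.
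Instead we sum the expansion under the integral sign and observe that the
integrand is subanalytic. It follows that the mollifications of the fundamental
solution, at all scales simultaneously, form one family in an o-minimal
structure.

Such a family has a bounded number of intervals of monotonicity on each line.
Its total variation is therefore controlled by its supremum, however fine the
scale. At frequency $\lambda$ this improves the Cauchy--Schwarz bound for the
$L^1$ norm of the kernel by a factor $\lambda^{-1/2}$. That factor is the
difference between $d$ and $d-1$.

Section~\ref{sec:prelim} collects the results we quote.
Section~\ref{sec:results} states the theorems and Section~\ref{sec:appl} gives
three applications. The integral representation is derived in
Section~\ref{sec:period} and the estimates are proved in
Section~\ref{sec:est}. Section~\ref{sec:further} lists what we have not been
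able to decide.

\subsection{Comparison with other techniques}

The proof in~\cite{SSS} cuts the frequency shell $|\xi|\sim\lambda$ into sectors
of aperture $\lambda^{-1/2}$ on which the phase is nearly linear. Near a
multiple characteristic the second derivatives of the roots are unbounded, and
these sectors are too wide. One can adapt the analysis to a given geometry.
Kamotski and Ruzhansky~\cite{KR} obtain $L^p$ estimates, even for variable
coefficients, when a system can be smoothly diagonalized and its roots cross
generically. Liess~\cite{Li} studies the conical points of crystal optics in
order to prove decay in time. Our argument makes no use of the local geometry.
The price is that it is confined to constant coefficients and gives no explicit
constants.

The idea of controlling an oscillatory integral by counting changes of
monotonicity in an o-minimal structure is due to Basu, Guo, Zhang and
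Zorin-Kranich~\cite{BGZZ}. They bound individual integrals, whereas we compare
two norms of a kernel. A similar gain of half a derivative appears in Tsikh's
criterion~\cite{Ts} for the absolute convergence of the Taylor series of a
meromorphic function of two variables. Our passage from kernel bounds to the
Hardy space follows the scheme of~\cite{SSS}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Multipliers and dyadic pieces}

We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The space $M_p$ consists of
the Fourier multipliers of $L^p(\R^d)$; matrices are treated entry by entry.
The norm of $M_p$ is invariant under dilations and under $p\mapsto p/(p-1)$.
We write $X\lesssim Y$ for $X\le CY$ when $C$ is independent of the time, the
scales, and the function to which an operator is applied.

Fix a smooth radial $\psi_*$ that equals one for $|\xi|\le1/2$ and zero for
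$|\xi|\ge1$, and put $\psi(\xi):=\psi_*(\xi)-\psi_*(2\xi)$. Then
$1=\psi_*(2\xi)+\sum_{j\ge0}\psi(2^{-j}\xi)$. For a tempered distribution $G$,
define $G_j$ by $\hat G_j(\xi)=\psi(2^{-j}\xi)\hat G(\xi)$.

An \emph{atom} of radius $\delta$ is a function $a$ of mean zero, supported in
a ball of radius $\delta$, with $\|a\|_2\le\delta^{-d/2}$. A bounded multiplier
maps the Hardy space $H^1$ to $L^1$ if it maps the atoms to a bounded subset of
$L^1$. We shall also use complex interpolation between $H^1$ and
$L^2$~\cite{FS}.

\subsection{Hyperbolic polynomials and propagators}

Write $z=(w,z')\in\C\times\C^d$ and $e=(1,0)$. Let $P=\sum_{l=0}^nP_{n-l}$ be a
polynomial of degree $n\geq1$ in $z$, split into homogeneous parts.

\begin{defn}[hyperbolicity]
The polynomial $P$ is hyperbolic if $P_n(e)\ne0$ and the real parts of the
roots $w$ of $P(w,i\xi)$ are bounded above as $\xi$ ranges over $\R^d$.
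\end{defn}

The first assertion below is G{\aa}rding's and the second is
Svensson's~\cite{Sv}. Both may be found in \cite[\S12.4]{Ho}.

\begin{pr}[the leading part dominates]\label{pr:sv}
Let $P$ be hyperbolic. Then $|P_n(e+i\zeta)|\ge|P_n(e)|$ for all
$\zeta\in\R^{1+d}$. Moreover, there is a constant $K$ such that the ratios
$v_l:=P_{n-l}/P_n$, $1\le l\le n$, satisfy $|v_l(e+i\zeta)|\le K$ for all
$\zeta\in\R^{1+d}$.
\end{pr}

\begin{defn}[propagator]
For a hyperbolic $P$, an arbitrary polynomial $R$ and $t>0$, the propagator is
\begin{equation}\label{eq:prop}
m_t(\xi):=\frac1{2\pi i}\oint e^{tw}\,\frac{R(w,i\xi)}{P(w,i\xi)}\,dw ,
\end{equation}
where the contour encloses all the roots. Its kernel $G^t$ is defined by
$\widehat{G^t}=m_t$.
\end{defn}

The roots are $O(1+|\xi|)$ for all complex $\xi$. Take as contour the boundary
of the union of the unit disks centered at the roots. One sees that $m_t$ is
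entire of exponential type and polynomially bounded on $\R^d$, uniformly for
$0<t<T$. By the Paley--Wiener--Schwartz theorem, the kernels $G^t$ with $0<t<T$
are supported in a fixed ball.

\subsection{Definable families}

A real function is \emph{globally subanalytic} if it is definable in the
structure $\R_{\rm an}$. This class contains the semialgebraic functions and the
restrictions of analytic functions to compact boxes, and it is closed under
sums, products and composition. We say \emph{definable} for definable in the
larger structure $\R_{\rm an,exp}$, which is o-minimal~\cite{DMM}. Complex
functions are treated through their real and imaginary parts. Partial
derivatives of definable functions, boundaries of definable sets and distances
to definable sets are again definable, also in families.

\begin{pr}[finiteness properties]\label{pr:omin}
\
\begin{enumerate}
\item[(i)] If $g(a,y)$ is globally subanalytic and integrable in $y$ for each
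$a$, then $a\mapsto\int g(a,y)\,dy$ is definable \cite{CLR,CM}.
\item[(ii)] The sets in a definable family have a bounded number of connected
components \cite[Chapter~3]{vdD}.
\item[(iii)] If $\{S_a\}$ is a definable family of subsets of a fixed ball, each
with empty interior, then the volume of $S_a^\rho$ is at most $C\rho$ for all
$a$ and all $0<\rho\le3$ \cite[Chapter~5]{YC}.
\end{enumerate}
\end{pr}

\section{Results}\label{sec:results}

\subsection{Hypotheses and the main estimate}

\begin{hyps}[$L^2$ hypotheses]\label{hyps}
\
\begin{enumerate}
\item The space dimension $d$ is at least two.
\item The polynomial $P$ is hyperbolic, $R$ is any polynomial, and $m_t$ is
given by~\eqref{eq:prop}.
\item There are a real number $s$ and a bounded set $I$ of positive times such
that $|m_t(\xi)|\le C\jap{\xi}^s$ for $t\in I$ and $\xi\in\R^d$.
\end{enumerate}
\end{hyps}

The last clause says that the propagator loses at most $s$ derivatives in
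$L^2$. The set $I$ may consist of a single time.

\begin{thm}[from $L^2$ to $L^p$]\label{th:main}
Assume the $L^2$ hypotheses. The following bounds hold uniformly for $t\in I$.
\begin{enumerate}
\item[(i)] $\|G^t_j\|_1\lesssim2^{j(s+(d-1)/2)}$ for all $j\ge0$.
\item[(ii)] The multiplier $\jap{\xi}^{-s-(d-1)/2}\,m_t$ maps $H^1$ to $L^1$.
\item[(iii)] The multiplier $\jap{\xi}^{-s-(d-1)\gamma_p}\,m_t$ belongs to $M_p$
for $1<p<\infty$.
\end{enumerate}
\end{thm}

The proof is completed in Section~\ref{ss:main}.

\begin{cor}[first order systems]\label{cor:system}
Suppose that~\eqref{eq:system} is well posed in $L^2$, meaning that
$\exp t(iA(\xi)+B)$ is bounded for $0\le t\le T$ and $\xi\in\R^d$.
Then~\eqref{eq:preview} holds.
\end{cor}

\Pf The polynomial $P(w,z')=\det(w-A(z')-B)$ has degree $N$ and $P_N(e)=1$.
Boundedness of the exponential bounds the real parts of its roots from above,
so $P$ is hyperbolic. By Cramer's rule each entry of $\exp t(iA(\xi)+B)$ has the
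form~\eqref{eq:prop}, with $R$ a cofactor. Apply Theorem~\ref{th:main} with
$s=0$. \Cox

\subsection{Systems that attain the bound}

Let $B=0$ and suppose that $e^{iA(\xi)}$ is bounded on $\R^d$. Then $A(\xi)$ is
diagonalizable with real eigenvalues. Its spectral projections are uniformly
bounded, being time averages of $e^{it(A(\xi)-\lambda)}$. Outside a proper real
algebraic cone $Z\ni0$ the number of distinct eigenvalues is constant, and
\begin{equation}\label{eq:spec}
e^{iA(\xi)}=\sum_a e^{i\lambda_a(\xi)}\,\Pi_a(\xi).
\end{equation}
Here the $\lambda_a$, taken in increasing order, and the $\Pi_a$ are analytic
and semialgebraic off $Z$. They are positively homogeneous of degrees one and
zero respectively. Let $r\le d-1$ be the largest rank of any of the Hessians
$\lambda_a''(\xi)$, and define
\[
\sigma(p):=\inf\{\sigma:\ \jap{\xi}^{-\sigma}e^{iA(\xi)}\in M_p\}.
\]

\begin{thm}[optimality]\label{th:sharp}
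For $1\le p\le\infty$ with $p\ne2$,
\[
r\gamma_p\le\sigma(p)\le(d-1)\gamma_p .
\]
Equality holds on the right if and only if $r=d-1$.
\end{thm}

The lower bound goes back to~\cite{Br2}. We include its short proof, along with
the proof of the rest, in Section~\ref{ss:sharp}.

\section{Three applications}\label{sec:appl}

\subsection{Waves in crystals}

Maxwell's equations in a biaxial crystal read
\[
\varepsilon\,\partial_tE=\curl H,\qquad \partial_tH=-\curl E ,
\]
where $\varepsilon$ is diagonal with distinct positive entries. Conservation of
energy gives well-posedness in $L^2$. By Corollary~\ref{cor:system} the loss in
$L^p(\R^3)$ is at most $2\gamma_p$, with or without a conductivity term.

To see that this is optimal, consider a positive root near $\xi=(0,0,1)$, where
it is simple. It is even in $\xi_1$ and in $\xi_2$. On each of the planes
$\xi_1=0$ and $\xi_2=0$ it is the square root of a positive definite quadratic
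form. Its Hessian in $(\xi_1,\xi_2)$ at this point is therefore diagonal with
positive entries. Hence $r=2$ and $\sigma(p)=2\gamma_p$.

The equations of anisotropic elasticity are $\partial_t^2u=-{\cal A}(D)u$, where
${\cal A}(\xi)$ is a matrix of quadratic forms, positive definite for
$\xi\neq0$. Take $P(w,i\xi)=\det(w^2+{\cal A}(\xi))$. The entries of
$\cos(t{\cal A}^{1/2})$ and of ${\cal A}^{-1/2}\sin(t{\cal A}^{1/2})$ are
propagators with $s=0$ and $s=-1$ respectively. Every elastic tensor thus obeys
the same fixed time $L^p$ estimates as the scalar wave equation.

\subsection{The Weyl functional calculus}

For Hermitian matrices $A_1,\dots,A_d$, Anderson's calculus~\cite{An} is defined
by
\[
f(A):=(2\pi)^{-d}\int\hat f(\xi)\,e^{iA(\xi)}\,d\xi .
\]
This is the pairing of $f(-x)$ with the kernel $G$ of $e^{iA(\xi)}$. The piece
$G_j$ interacts only with the neighboring dyadic pieces of $f$, so
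Theorem~\ref{th:main}(i) gives
\[
\|f(A)\|\lesssim\|f\|_\infty+\sum_{j\ge0}2^{j(d-1)/2}\|f_j\|_\infty .
\]
In particular, the calculus extends to H\"older functions of any order greater
than $(d-1)/2$.

\subsection{The system of real symmetric matrices}\label{ss:sym}

Let $d=N(N+1)/2$ and identify $\R^d$ with the real symmetric $N\times N$
matrices, with $x\cdot\xi=\tr(x\xi)$. Let $A(\xi)=\xi$. The gradient of a simple
eigenvalue is the projection onto its eigenvector. These projections form a
manifold of dimension $N-1$, so $r=N-1$.

\begin{thm}[excess loss]\label{th:sym}
Let $N\ge4$ and $1\le p\le2$. Then $\sigma(p)\ge N-2-d(1-1/p)$. In particular,
$\sigma(p)>r\gamma_p$ for all $p$ sufficiently close to one.
\end{thm}

\Pf Define the compactly supported distribution $G$ by
$\hat G(\xi)=\tr e^{-i\xi}$, so that $\langle G,e^{x\cdot\xi}\rangle=\tr e^\xi$.
For each integer $k\ge1$ and each real $w$ exceeding the eigenvalues of $\xi$,
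\begin{equation}\label{eq:wishart}
\det(w-\xi)^{-k/2}=\pi^{-Nk/2}\int_{\R^{N\times k}}
e^{-\tr((w-\xi)XX^T)}\,dX .
\end{equation}

We first locate the support of $G$. Take $k=2$ and use polar coordinates. This
shows that $1/\det(w-\xi)$ is the Laplace transform in $t$ of a constant
multiple of
\[
t^{N-1}\int_{|X|=1}e^{t\,\xi\cdot XX^T}dX .
\]
The Laplace transform of $\tr e^{t\xi}$ is $\partial_w\det(w-\xi)/\det(w-\xi)$.
Hence $\tr e^{t\xi}$ is obtained from the displayed function by applying a
polynomial in $\partial_t$ and $\xi$. Setting $t=1$ exhibits $G$ as a sum of
derivatives of measures carried by matrices of rank at most two.

Next we show that $\langle G,\det\rangle\ne0$. Let $\det(\partial)$ be the
constant coefficient operator in $\xi$ that multiplies $e^{x\cdot\xi}$ by
$\det x$. Apply it to~\eqref{eq:wishart} with $w=1$ and use the Cauchy--Binet
formula. With $\alpha=k/2$ we get
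\[
\det(\partial)\det(1-\xi)^{-\alpha}\Big|_{\xi=0}
=\prod_{j=0}^{N-1}\Bigl(\alpha-\frac j2\Bigr).
\]
Both sides are polynomials in $\alpha$, so this holds for all $\alpha$.
Differentiate at $\alpha=0$. Since $-\log\det(1-\xi)=\sum_j\tr\xi^j/j$, we find
that $\det(\partial)\tr\xi^N\ne0$. This number is $N!\,\langle G,\det\rangle$.

Now suppose that $\|G_j\|_1\lesssim2^{j\sigma}$ for some $0<\sigma<N-2$. Let
$\chi_\epsilon$ equal one near the support of $G$, vanish outside its
$\epsilon$-neighborhood, and have $k$th derivatives $O(\epsilon^{-k})$. The
determinant vanishes to order at least $N-2$ at every matrix of rank at most
two. Hence $\chi_\epsilon\det$ has $k$th derivatives $O(\epsilon^{N-2-k})$, and
\[
|\langle G,\det\rangle|=|\langle G,\chi_\epsilon\det\rangle|
\lesssim\sum_{j\ge0}2^{j\sigma}\epsilon^{N-2}\min\{1,(2^j\epsilon)^{-N}\}
\lesssim\epsilon^{N-2-\sigma}.
\]
Letting $\epsilon\to0$ gives a contradiction.

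Finally, if $\jap{\xi}^{-\sigma}e^{i\xi}\in M_p$ with $\sigma\ge0$, then
$\|G_j\|_p\lesssim2^{j(\sigma+d(1-1/p))}$. Outside a fixed ball the $G_j$ are
rapidly decreasing, uniformly in $j$, so the same bound holds for $\|G_j\|_1$.
Therefore $\sigma+d(1-1/p)\ge N-2$. The last assertion follows because
$N-2>(N-1)/2$. \Cox

\section{The propagator as an integral over a cycle}\label{sec:period}

Let $W(z):=w^2-z'\cdot z'$ be the symbol of the wave operator. For real
$\zeta=(\zeta_0,\zeta')$ we have
\begin{equation}\label{eq:W}
|W(e+i\zeta)|=|1+i(\zeta_0+|\zeta'|)|\;|1+i(\zeta_0-|\zeta'|)|\ge\jap{\zeta}.
\end{equation}
Fix $M:=d+2$. The polynomial $PW^M$ is hyperbolic, and the extra factor makes
all the integrals below converge absolutely. For large $c$, define
\[
F(t,x):=(2\pi)^{-d-1}\int_{\R^{1+d}}
\frac{e^{(t,x)\cdot z}}{P(z)W(z)^M}\,d\zeta,\qquad z=ce+i\zeta .
\]
Define polynomials $C_j$ in $v=(v_1,\dots,v_n)$ by
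\[
\sum_{j\ge0}C_j(v)y^j=\Bigl(1+\sum_{l=1}^nv_ly^l\Bigr)^{-1}.
\]
If all $|v_l|\le K$ then $|C_j(v)|\le(K+1)^j$, by comparison with
$(1-K\sum_{l\ge1}y^l)^{-1}$. Consequently, with $q:=n+2M-d-1$, the function
\[
\Psi(t,v):=\sum_{j\ge0}C_j(v)\frac{t^{q+j}}{(q+j)!}
\]
is entire in $(t,v)$.

\begin{lem}[radial integration]\label{lem:radial}
For $t>0$ and $x,\xi\in\R^d$, put $\zeta(\xi):=(-x\cdot\xi/t,\ \xi)$. Then
\begin{equation}\label{eq:period}
F(t,x)=(2\pi)^{-d}\int_{\R^d}\frac{\Psi(t,v(z))}{P_n(z)\,W(z)^M}\,d\xi,
\qquad z=e+i\zeta(\xi),
\end{equation}
where $v(z)$ is the vector of ratios from Proposition~\ref{pr:sv}.
\end{lem}

\Pf The rational function $R_j:=C_j(v)/(P_nW^M)$ is homogeneous of degree
$-n-2M-j$. By Proposition~\ref{pr:sv}, by~\eqref{eq:W} and by homogeneity,
\begin{equation}\label{eq:Rj}
|R_j(ce+i\zeta)|\le C\,c^{-n-2M}\Bigl(\frac{K+1}{c}\Bigr)^j\jap{\zeta/c}^{-M}
\qquad(c>0).
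\end{equation}
For $c>K+1$ we therefore have $1/(PW^M)=\sum_jR_j$ on the chain of integration,
and the series may be integrated term by term.

Parametrize the chain by $z=we+i\zeta(\xi)$, with $\Real w=c$ and $\xi\in\R^d$.
This is a shear of Jacobian one, and $(t,x)\cdot z=tw$. The $j$th term becomes
\[
(2\pi)^{-d}\,\frac1{2\pi i}\int_{\Real w=c}e^{tw}g_j(w)\,dw,\qquad
g_j(w):=\int_{\R^d}R_j(we+i\zeta(\xi))\,d\xi .
\]
By~\eqref{eq:Rj}, $g_j$ is holomorphic for $\Real w>0$. For real $w>0$ the
substitution $\xi\mapsto w\xi$ gives $g_j(w)=w^{-(q+j+1)}g_j(1)$. By analytic
continuation this holds throughout the half-plane. The $j$th term is thus
$(2\pi)^{-d}g_j(1)\,t^{q+j}/(q+j)!$. The bound~\eqref{eq:Rj} with $c=1$ permits
us to sum over $j$ inside the integral defining $g_j(1)$, which
yields~\eqref{eq:period}. \Cox

\medskip
For a positive integer $k$, let $\phi(x):=\max\{1-|x|^2,0\}^k$ and
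$\phi_h(x):=h^{-d}\phi(x/h)$. This mollifier is semialgebraic in $(x,h)$. It
satisfies $|\hat\phi(\xi)|\le C\jap{\xi}^{-k}$, and $\hat\phi(\xi)>0$ for
$|\xi|\le1$.

\begin{pr}[propagators are definable]\label{pr:tame}
Fix $P$, $R$ and $T$. For all sufficiently large $k$, the function
\[
(t,h,x)\longmapsto(G^t*\phi_h)(x)
\]
is definable on $(0,T)\times(0,1]\times\R^d$.
\end{pr}

\Pf By Proposition~\ref{pr:sv}, the arguments of $\Psi$ in~\eqref{eq:period}
stay in a compact box. The integrand is therefore a globally subanalytic
function of $(t,x,\xi)$. It is $O(\jap{\xi}^{-M})$, uniformly in $t$ and $x$.
Hence
\[
U(t,h,x):=(F(t,\cdot)*\phi_h)(x)
\]
is an absolutely convergent integral over $\R^{2d}$ of a globally subanalytic
function. By Proposition~\ref{pr:omin}(i), $U$ is definable.

Close the $w$-contour to the left in the definition of $F$. This shows that the
Fourier transform of $F(t,\cdot)$ is the propagator~\eqref{eq:prop} with
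numerator $1$ and denominator $PW^M$. Each of its $t$-derivatives is
polynomially bounded in $\xi$, and applying $(RW^M)(\partial_t,i\xi)$ to it
gives $m_t$. For large $k$ the function $U$ therefore has as many continuous
derivatives in $(t,x)$ as we need, and
\[
G^t*\phi_h=(RW^M)(\partial_t,\partial_x)\,U .
\]
Derivatives of definable functions are definable. \Cox

\section{Estimates}\label{sec:est}

\subsection{Variation along lines}

\begin{lem}[variation of a definable function]\label{lem:var}
Let $f$ range over a definable family of complex $C^1$ functions on $\R^d$, all
supported in one ball. Let $\partial$ denote differentiation in a coordinate
direction. Then, uniformly over the family:
\begin{enumerate}
\item[(i)] on every line $\ell$ in that direction,
\[
\|\partial f\|_{L^1(\ell)}\lesssim
\|f\|_{L^2(\ell)}^{1/2}\,\|\partial f\|_{L^2(\ell)}^{1/2};
\]
\item[(ii)] there is a set $\Sigma$, depending on $f$, such that for all
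$0<\rho\le3$,
\[
|\Sigma^\rho|\lesssim\rho\qquad\text{and}\qquad
\int_{\R^d\setminus\Sigma^\rho}|\partial f|\lesssim\rho^{-1/2}\|f\|_2 .
\]
\end{enumerate}
\end{lem}

\Pf By treating real and imaginary parts separately, and taking the union of the
two sets $\Sigma$, we may assume that $f$ is real.

By Proposition~\ref{pr:omin}(ii), the sets $\ell\cap\{\pm\partial f>0\}$ consist
of a bounded number of intervals. The integral of $|\partial f|$ over each
interval is at most $2\sup_\ell|f|$. Since
$\sup_\ell f^2\le2\|f\|_{L^2(\ell)}\|\partial f\|_{L^2(\ell)}$, this proves~(i).

For~(ii), let $\Sigma$ be the union of the boundaries of the open sets
$\{\partial f>0\}$ and $\{\partial f<0\}$. These sets $\Sigma$ form a definable
family and have empty interior, so $|\Sigma^\rho|\lesssim\rho$ by
Proposition~\ref{pr:omin}(iii).

The set $\ell\setminus\Sigma^\rho$ has a bounded number of components,
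uniformly in $f$, $\ell$ and $\rho$. Let $J$ be one of them. The open interval
obtained by extending $J$ a distance $\rho$ in both directions misses $\Sigma$,
so $f$ is monotone there. For $y\in J$ it follows that $|f|\ge|f(y)|$ on one of
the two intervals of length $\rho$ adjacent to $y$. Thus
$|f(y)|\le\rho^{-1/2}\|f\|_{L^2(\ell)}$, and
\[
\int_J|\partial f|\le2\sup_J|f|\le2\rho^{-1/2}\|f\|_{L^2(\ell)} .
\]
Sum over $J$, integrate over the lines that meet the supporting ball, and apply
the Cauchy--Schwarz inequality. \Cox

\subsection{Proof of Theorem~\ref{th:main}}\label{ss:main}

Put $\sigma:=s+(d-1)/2$. Fix an odd integer $L\ge|s|$. Fix also
$k\ge L+|s|+d+2$ large enough for Proposition~\ref{pr:tame}. For $0<h\le1$ and
$1\le l\le d$, define
\[
f:=(h\partial_l)^L(G^t*\phi_h),\qquad D_l:=h\,\partial_lf .
\]
The functions $f$ form a definable family with parameters $(t,h)$, and they are
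supported in a fixed ball. From now on $t\in I$.

If $s\ge0$ then $\jap{\xi}^s\le h^{-s}\jap{h\xi}^s$, while if $s<0$ then
$\jap{\xi}^s\le h^{-s}|h\xi|^s$. In either case the $L^2$ hypotheses give
\begin{equation}\label{eq:L2}
|\hat f(\xi)|+|\hat D_l(\xi)|\lesssim h^{-s}\jap{h\xi}^{-d-1},\qquad
\|f\|_2+\|D_l\|_2\lesssim h^{-s-d/2}.
\end{equation}

\subsubsection*{The kernel bounds}

Let $V$ be a measurable set of lines in direction $l$. We write $|V|$ for its
$(d-1)$-dimensional measure and use the same letter for the union of its lines.
Lemma~\ref{lem:var}(i) and H\"older's inequality give
\begin{equation}\label{eq:lines}
\|D_l\|_{L^1(V)}\lesssim h^{1/2}\,|V|^{1/2}\,
\|f\|_{L^2(V)}^{1/2}\,\|D_l\|_{L^2(V)}^{1/2}.
\end{equation}
Take for $V$ all the lines that meet the supporting ball. Together
with~\eqref{eq:L2} and Lemma~\ref{lem:var}(ii), this yields
\begin{equation}\label{eq:L1}
h^\sigma\|D_l\|_1\lesssim1,\qquad
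h^\sigma\int_{\R^d\setminus\Sigma^\rho}|D_l|\lesssim(h/\rho)^{1/2}
\qquad(0<\rho\le3).
\end{equation}
Here $\Sigma$ depends on $t$, $h$ and $l$, and $|\Sigma^\rho|\lesssim\rho$.

Because $L+1$ is even and $\hat\phi>0$ on the support of $\psi$, the function
\[
\eta(\xi):=\frac{\psi(\xi)}{\hat\phi(\xi)\sum_l(i\xi_l)^{L+1}}
\]
is smooth and supported in an annulus. For $h=2^{-j}$ we have
\begin{equation}\label{eq:LP}
\hat G^t_j(\xi)=\eta(h\xi)\sum_{l=1}^d\hat D_l(\xi).
\end{equation}
Part~(i) now follows from the first bound in~\eqref{eq:L1}.

\subsubsection*{The endpoint}

We prove~(ii) for the multiplier $\jap{\xi}^{-\sigma-i\tau}m_t$, with a bound
that grows polynomially in the real parameter $\tau$. This dependence is
suppressed in the notation. The part of the multiplier cut off by $\psi_*(2\xi)$
is smooth and compactly supported, uniformly in $t$, so its kernel is
integrable.

By~\eqref{eq:LP}, the $j$th dyadic part has kernel
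$h^{\sigma+i\tau}\sum_lD_l*\kappa_h$, where $h=2^{-j}$ and
\[
\hat\kappa_h(\xi):=(h^2+|h\xi|^2)^{-(\sigma+i\tau)/2}\,\eta(h\xi).
\]
The rescaled functions $h^d\kappa_h(hx)$ form a bounded set of Schwartz
functions. Let $a$ be an atom of radius $\delta$, which we may take to be
centered at the origin, and put $b:=\kappa_h*a$. It suffices to show, for each
$l$, that
\begin{equation}\label{eq:goal}
\sum_{h=2^{-j}}h^\sigma\|D_l*b\|_1\lesssim1 .
\end{equation}

If $h\ge\delta$, the mean zero condition gives $\|b\|_1\lesssim\delta/h$.
By~\eqref{eq:L1}, these terms have a bounded sum.

If $h<\delta$, let $b_0$ be the restriction of $b$ to $\{|x|\le2\delta\}$. Then
\[
\|b-b_0\|_1\lesssim h/\delta,\qquad\|b_0\|_1\lesssim1,\qquad
\|b_0\|_2\lesssim\delta^{-d/2}.
\]
The contributions of $b-b_0$ have a bounded sum, again by~\eqref{eq:L1}. For
$b_0$, Plancherel's theorem and~\eqref{eq:L2} give
\begin{equation}\label{eq:planch}
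h^\sigma\|D_l*b_0\|_2\lesssim h^{(d-1)/2}\delta^{-d/2}.
\end{equation}

Suppose first that $\delta\ge1$. Then $D_l*b_0$ is supported in a ball of radius
$O(\delta)$, so $h^\sigma\|D_l*b_0\|_1\lesssim h^{(d-1)/2}$.

Suppose next that $h<\delta<1$. The set $\Sigma^{3\delta}$ has volume
$O(\delta)$, so~\eqref{eq:planch} gives
\[
h^\sigma\int_{\Sigma^{3\delta}}|D_l*b_0|\lesssim(h/\delta)^{(d-1)/2}.
\]
If $x\notin\Sigma^{3\delta}$ and $|y|\le2\delta$, then
$x-y\notin\Sigma^\delta$. The second bound in~\eqref{eq:L1} therefore gives
\[
h^\sigma\int_{\R^d\setminus\Sigma^{3\delta}}|D_l*b_0|\lesssim(h/\delta)^{1/2}.
\]
Since $d\ge2$, each of these bounds has a bounded sum over dyadic $h$ in the
range where it applies. This proves~\eqref{eq:goal} and part~(ii).

\subsubsection*{Interpolation}

Consider the analytic family $\jap{\xi}^{-s-\theta(d-1)/2}m_t$. It is bounded on
$L^2$ when $\Real\theta=0$. It maps $H^1$ to $L^1$ when $\Real\theta=1$, with
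polynomial growth in ${\rm Im}\,\theta$. For $1<p\le2$, interpolation shows that
the member with $\theta=2\gamma_p$ lies in $M_p$. Duality covers $2\le p<\infty$.
This proves~(iii). \Cox

\subsection{Proof of Theorem~\ref{th:sharp}}\label{ss:sharp}

The upper bound follows from Theorem~\ref{th:main}, using part~(i) when $p=1$ or
$p=\infty$.

\subsubsection*{The lower bound}

By duality we may take $p>2$. Choose a root $\lambda_a$ and a nonzero smooth
cutoff $\chi$ with small support, disjoint from $Z$, on which a fixed
$r\times r$ principal minor of $\lambda_a''$ does not vanish.

Suppose that $\jap{\xi}^{-\sigma}e^{iA(\xi)}\in M_p$. Multiply by
$\jap{\xi}^\sigma(\chi\Pi_a)(h\xi)$, take the trace, and rescale. We find that
$\chi e^{i\lambda_a/h}$ has $M_p$ norm $O(h^{-\sigma})$.

Define $g$ by $\hat g=\chi e^{-i\lambda_a/h}$. Stationary phase in $r$ variables
gives $\|g\|_\infty\lesssim h^{r/2}$. Also $\|g\|_2\lesssim1$, so
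$\|g\|_p\lesssim h^{r\gamma_p}$. The multiplier maps $g$ to a nonzero function
that does not depend on $h$. Hence $\sigma\ge r\gamma_p$.

\subsubsection*{A gain when $r\le d-2$}

Let $Y$ be the set of all vectors $-\nabla\lambda_a(\xi)$ with $\xi\notin Z$. It
is semialgebraic of dimension $r$. It is bounded, because
$(\partial_j\lambda_a)\Pi_a=\Pi_aA_j\Pi_a$.

Use the notation of Section~\ref{ss:main} for the entries of $e^{iA(\xi)}$, with
$s=0$ and $t=1$. Put $\beta(\xi):=(i\xi_l)^L\hat\phi(\xi)$. This function is
$O(\jap{\xi}^{-d-1})$ and has bounded derivatives. By~\eqref{eq:spec},
\[
f(x)=(2\pi h)^{-d}\sum_a\int
e^{i(x\cdot\xi+\lambda_a(\xi))/h}\,\Pi_a(\xi)\beta(\xi)\,d\xi .
\]
For small $\rho$, choose a cutoff $\chi$ with $j$th derivatives $O(\rho^{-j})$
such that
\begin{itemize}
\item $\chi$ is supported where $|\xi|\le2/\rho$ and $\dist(\xi,Z)\ge\rho$;
\item $\chi=1$ where $|\xi|\le1/\rho$ and $\dist(\xi,Z)\ge3\rho$.
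\end{itemize}
Split the integral using $1=\chi+(1-\chi)$.

For $\varrho\ge1$, the part of $Z^{3\rho}$ in the ball of radius $\varrho$ has
volume $O(\rho\varrho^{d-1})$, by Proposition~\ref{pr:omin}(iii) and scaling.
Hence $\|(1-\chi)\beta\|_2\lesssim\rho^{1/2}$. By Plancherel's theorem, the
corresponding part of $f$ has $L^2$ norm $O(h^{-d/2}\rho^{1/2})$.

On the support of $\chi$, the derivatives of $\lambda_a$ and $\Pi_a$ up to order
$d+1$ are bounded by a power of $1/\rho$, because they are semialgebraic and
continuous off $Z$. If $x\notin Y^\rho$ then $|x+\nabla\lambda_a|\ge\rho$.
Integrating by parts $d$ times shows that the remaining part of $f(x)$ is then
$O(\rho^{-C})$ for a fixed $C$.

Take $\rho=h^\epsilon$ with $\epsilon>0$ small. Since $f$ is supported in a
fixed ball, we conclude that
\begin{equation}\label{eq:gain}
\|f\|_{L^2(\R^d\setminus Y^\rho)}\lesssim h^{-d/2}\rho^{1/2}.
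\end{equation}

The projection of $Y$ along the $l$th axis has dimension at most $d-2$. The
lines in that direction that meet $Y^\rho$ therefore have measure $O(\rho)$.
Apply~\eqref{eq:lines} to these lines using~\eqref{eq:L2}, and to the other
lines meeting the supporting ball using~\eqref{eq:gain}. The result is
\[
\|D_l\|_1\lesssim h^{-(d-1)/2}\rho^{1/4}.
\]
By~\eqref{eq:LP}, $\|G_j\|_1\lesssim2^{j((d-1)/2-\epsilon/4)}$. Interpolating
with the uniform bound in $L^2$ and summing over $j$ gives
$\sigma(p)\le(d-1-\epsilon/2)\gamma_p$. The inequality on the right of
Theorem~\ref{th:sharp} is therefore strict when $r\le d-2$. When $r=d-1$ the
upper and lower bounds coincide. \Cox

\section{Further questions}\label{sec:further}

\begin{enumerate}
\item We have not determined $\sigma(p)$ when $r<d-1$.
Theorem~\ref{th:sym} shows that it can exceed $r\gamma_p$. Is there a formula
for it in terms of the leading homogeneous parts of the characteristic
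polynomial along the strata of its zero set?

\item The constants in Theorem~\ref{th:main} come from general finiteness
theorems. For Hermitian matrices of norm at most one, how fast must the constant
in~\eqref{eq:preview} grow with $N$?

\item Does~\eqref{eq:preview} hold locally for symmetric hyperbolic systems with
analytic coefficients and arbitrary multiplicities? The proof of
Proposition~\ref{pr:tame} uses constant coefficients in an essential way. The
estimates, however, depend mainly on bounds for the number of oscillations of
the mollified kernel, and such bounds might have another source.
\end{enumerate}

\end{document}
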